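\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
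\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\ed}{edim}

\title{Special Isogenies and Saturation of Fusion Rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the least saturation factor for the fusion rules of $\Spin_{2n+1}$ is $2$, for every $n\ge2$. We also prove that the multiplicative eigenvalue problem for $\SO(2n+1)$ is the restriction of the one for $\SU(2n+1)$. Both results rest on a properness theorem for rational curves in Grassmannians, which we obtain by passing through the special isogeny $\SO_{2n+1}\to\Sp_{2n}$ in characteristic~$2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected complex algebraic group with highest root $\theta$, and let $\ell$ be a positive integer. A dominant weight $\lambda$ is \emph{of level $\ell$} if $\langle\lambda,\theta^\vee\rangle\le\ell$. Given weights $\lambda_1,\dots,\lambda_s$ of level $\ell$, write
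\[
[\lambda_1,\dots,\lambda_s]^G_\ell
\]
for the dimension of the corresponding space of conformal blocks on $\PP$ with $s$ marked points. It does not depend on the points. For $s=3$ these numbers are the fusion coefficients of $G$, and for large $\ell$ they count the invariants in $V(\lambda_1)\otimes\cdots\otimes V(\lambda_s)$.

Call $d$ a \emph{saturation factor} for the fusion rules of $G$ if, whenever $\lambda_1+\cdots+\lambda_s$ is in the root lattice,
\begin{equation}\label{sat}
[m\lambda_1,\dots,m\lambda_s]^G_{m\ell}>0\text{ for some }m\ge1
\ \Longrightarrow\ [d\lambda_1,\dots,d\lambda_s]^G_{d\ell}>0 .
\end{equation}
The analogous notion for tensor products has been studied extensively. One may take $d=1$ for $\SL_N$ \cite{KT}, and explicit factors are known for all groups \cite{KM}. One may take $d=2$ for the symplectic and special orthogonal groups (see \cite{BK1} and \cite{Sa}) and for $\Spin_{2n+1}$ \cite{HS}, and a recent preprint \cite{O} obtains $d=1$ for $\Spin_{2n}$. For fusion rules, Belkale proved \eqref{sat} with $d=1$ for $\SL_N$ \cite{B}. Belkale and Kiers raised the question for other groups and found that $d=1$ fails for $\Spin_8$ \cite[Proposition~16.1]{BKi}. To our knowledge, no factor independent of the rank has been found for any other family of groups.

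Here we settle the question in type $B$. Throughout, $n\ge2$ and $N=2n+1$. Theorem~\ref{main} below states that \emph{the implication \eqref{sat} holds for $G=\Spin_N$ with $d=2$}, for all $\ell$ and $s$. It fails with $d=1$.

Along the way, we compare $\Spin_N$ with $\SL_N$. Writing $\bar\mu$ for the restriction to $\Spin_N$ of an $\SL_N$-weight $\mu$, we show in Theorem~\ref{restrict} that
\begin{equation}\label{res}
[\mu_1,\dots,\mu_s]^{\SL_N}_\ell>0\ \Longrightarrow\ [\bar\mu_1,\dots,\bar\mu_s]^{\Spin_N}_{2\ell}>0 .
\end{equation}
For example, it follows that if $s$ conjugacy classes of the compact group $\SO(N)$ are given, and there are \emph{unitary} matrices with these spectra and product~$1$, then there are \emph{orthogonal} ones (Theorem~\ref{eigen}). The additive versions of these two statements are due to Belkale and Kumar \cite{BK1}, who proved them for $\Sp_{2n}$ as well. In the multiplicative setting, the symplectic analogue of Theorem~\ref{eigen} is false (see Remark~\ref{last}(b)).

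The proofs have two parts. In the first, we show that for generic orthogonal flags, the space of maps from $\PP$ to an ordinary Grassmannian subject to Schubert conditions has the expected dimension (Theorem~\ref{proper}). For constant maps this is proved in \cite{BK1} (see also \cite{So}), and from \cite{BK1} we take the plan of sorting subspaces by their radicals and then comparing types $B$ and $C$. The comparison there uses the proportionality of the Schubert structure constants of the two types. This is not available for curves of positive degree, since the quantum parameters have different degrees. We use instead the idea of Kumar and Stembridge \cite{KS}, who obtained inequalities over $\C$ from an isogeny that exists only in characteristic $p$. We reduce an isotropic subbundle modulo~$2$, apply the isogeny $\SO_N\to\Sp_{2n}$, and lift the result back to characteristic~$0$.

In the second part, we use this dimension estimate to construct a nonzero theta function. The argument adapts Schofield's analysis of general homomorphisms of quiver representations \cite{Sc}. (Related counts, with one of the two objects held fixed, appear in \cite{C} and \cite{PR}, and theta functions are applied to saturation in \cite{B}, \cite{BK1} and \cite{Sa}.)

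\section{The isogeny argument}

Let $V$ be the free $\Z$-module with basis $v_1,\dots,v_N$ and quadratic form
\[
q=x_1x_N+\cdots+x_nx_{n+2}+x_{n+1}^2,
\]
and give $W=V/\Z v_{n+1}$ the alternating form $\sum_{j\le n}(x_jy_{N+1-j}-x_{N+1-j}y_j)$. Over any field, a subspace of $V$ or $W$ is \emph{isotropic} if the relevant form vanishes on it. An \emph{isotropic flag} is a chain $F_0\subset\cdots\subset F_N$ in which $F_j$ is isotropic of dimension $j$ and $F_{N-j}=F_j^\perp$ for $0\le j\le n$. Thus $F_n=F_{n+1}$ in the case of $W$.

The \emph{position} of a subspace $U$ relative to a flag is $A=\{j:U\cap F_j\ne U\cap F_{j-1}\}$. There is a basis $(u_j)$ adapted to the flag such that $U$ is spanned by the $u_j$ with $j\in A$. (For $W$, the index $n+1$ is omitted.) Define
\[
\sigma(A)=\bigl|\{(j,k)\in A\times A:\ j\le k,\ j+k\le N\}\bigr| .
\]

For $e\in\{0,1\}$, consider the orthogonal bundle
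\[
\cV_e=\cO(e)v_1\oplus\cO v_2\oplus\cdots\oplus\cO v_{N-1}\oplus\cO(-e)v_N
\]
on $\PP$ and the symplectic bundle $\cW_e=\cV_e/\cO v_{n+1}$, both trivialized over $\mathbb A^1$. When $e=1$, let $\cP=\cO(1)v_1$. This is the only line subbundle of positive degree. Hence every subbundle has degree at most $1$, and a subbundle not containing $\cP$ is a sum of line bundles of degree $\le0$. When $e=0$, we agree that no subbundle contains $\cP$.

A \emph{configuration} consists of distinct points $z_1,\dots,z_s\in\mathbb A^1$ and an isotropic flag $F^i_\bullet$ in the fiber at each $z_i$. The orthogonal and symplectic configurations form schemes $\cB$ and $\cB'$, each smooth over $\Z$ with geometrically irreducible fibers. A configuration over a field is \emph{generic} if it lies over the generic point of one of these fibers.

Given a configuration and an isotropic subbundle $\cJ$ of rank $r$ and degree $d$, whose fiber at $z_i$ has position $A_i$, set
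\[
\delta(\cJ)=(r+1)d-\binom{r+1}2+\sum_{i=1}^s\sigma(A_i).
\]
By Riemann--Roch, $\delta(\cJ)=\sum_i\sigma(A_i)-\chi((\Sym^2\cJ)^*)$.

\begin{lemma}\label{symp}
For a generic symplectic configuration over an algebraically closed field of characteristic $p>0$, every isotropic subbundle $\cJ\subset\cW_e$ satisfies $\delta(\cJ)\le\max(0,\deg\cJ)$.
\end{lemma}

\begin{proof}
Suppose first that $\cJ$ does not contain $\cP$. We show that $\delta(\cJ)\le0$, by an argument valid for all $n\ge1$.

In every characteristic, $\mathfrak{sp}(W)$ is the space $(\Sym^2W)^*$ of symmetric bilinear forms. The stabilizer of an isotropic subspace $U$ is the annihilator of $U\cdot U^\perp$, so the tangent space of the isotropic Grassmannian at $U$ is $(U\cdot U^\perp)^*$. Let $\mathcal M$ be the $\Z$-scheme of isotropic subbundles of $\cW_e$ of rank $r$ and degree $d$ that do not contain $\cP$. Its obstruction space at a point $\cJ'$ is $H^1((\cJ'\cdot\cJ'^\perp)^*)$, which is dual to $\Hom(\cO(2),\cJ'\cdot\cJ'^\perp)$. A nonzero map $\cO(2)\to\Sym^2\cW_e$ has image $\cP\cdot\cP$, and this has nonzero image in $\Sym^2(\cW_e/\cJ')$. So the obstruction space is zero, and $\mathcal M$ is smooth over $\Z$.

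Let $Y\subset\mathcal M\times\cB'$ be the subscheme on which the positions are $A_1,\dots,A_s$. The flags in a given position relative to an isotropic subspace form a smooth fibration over the isotropic Grassmannian, so $Y$ is also smooth over $\Z$. The point of $Y$ defined by $\cJ$ is therefore a specialization of a point $y$ of characteristic $0$. The local ring of $\cB'$ at the generic point of its fiber over $p$ is a discrete valuation ring, so $y$ lies over the generic point of $\cB'$. Thus $Y_\C\to\cB'_\C$ is dominant, and its differential is surjective at some complex point $(\cJ',z,F)$.

At this point, move each flag $F^i_\bullet$ by an arbitrary $\xi_i\in(\Sym^2W)^*$, keeping the $z_i$ fixed. By surjectivity, there is a section $\psi$ of $(\cJ'\cdot\cJ'^\perp)^*$ such that each $\psi(z_i)$ agrees with $\xi_i$ modulo the Borel subalgebra of $F^i_\bullet$. That subalgebra annihilates $F^i_j\cdot F^i_k$ for $j+k\le N$. Hence global sections of $(\Sym^2\cJ')^*$ take arbitrarily prescribed values on the $\sum_i\sigma(A_i)$ products $u_ju_k$ with $j,k\in A_i$ and $j+k\le N$. Since $(\Sym^2\cJ')^*$ is a sum of line bundles of degree $\ge0$,
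\[
\sum_i\sigma(A_i)\le h^0((\Sym^2\cJ')^*)=\binom{r+1}2-(r+1)d .
\]

Now suppose that $\cP\subset\cJ$. Then $\cJ/\cP$ is an isotropic subbundle of rank $r-1$ and degree $d-1$ in the trivial bundle $\cP^\perp/\cP$, and the flags induced on this bundle are generic. By genericity, $\cP$ has position $\{N\}$ at each $z_i$. So $N\in A_i$, and the position of $\cJ/\cP$ is $\{j-1:j\in A_i,\ j\ne N\}$. Computed with $N-2$ in place of $N$, this set has the same value of $\sigma$ as $A_i$. Consequently $\delta(\cJ)=\delta(\cJ/\cP)+d\le d$, by the first case.
\end{proof}

This proof does not apply to $\cV_e$, because the tangent spaces of an orthogonal Grassmannian involve $\wedge^2U^*$ in place of $\Sym^2U^*$. The isogeny shows that the conclusion holds nonetheless.

\begin{theorem}\label{orth}
For a generic orthogonal configuration over $\C$, every isotropic subbundle $\cJ\subset\cV_e$ satisfies $\delta(\cJ)\le\max(0,\deg\cJ)$.
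\end{theorem}

\begin{proof}
The subbundle $\cJ$ is defined over a finitely generated extension of the function field of $\cB$. This extension is the fraction field of a discrete valuation ring $R$ that dominates the local ring of $\cB$ at the generic point of its fiber over $2$. Our configuration extends over $R$, and it specializes to a generic configuration over the algebraic closure $\Bbbk$ of the residue field.

Recall that if $\mathcal U$ is a vector bundle on $\PP_R$, then a subbundle of its general fiber has a flat limit in $\mathcal U_\Bbbk$. We call the saturation of this limit the \emph{specialization} of the subbundle. Its degree is at least that of the original. In particular, $\cJ$ specializes to an isotropic subbundle $\bar\cJ$ of degree $\bar d\ge d$, say with positions $\bar A_i$.

Next, let $\mathcal U$ be the bundle of rational sections of $\wedge^2\cV_e\oplus\cV_e$ whose only poles are simple poles at the $z_i$, with residues in
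\[
\Bigl(\sum_{j+k\le N}F^i_j\wedge F^i_k\Bigr)\oplus F^i_n .
\]
Using the bases $(u_j)$, we see that the saturation of $\wedge^2\cJ\oplus\cJ$ in $\mathcal U$ has degree $rd+\sum_i\sigma(A_i)$. Its specialization is the saturation of $\wedge^2\bar\cJ\oplus\bar\cJ$, so $rd+\sum_i\sigma(A_i)\le r\bar d+\sum_i\sigma(\bar A_i)$. Equivalently,
\begin{equation}\label{special}
\delta(\cJ)\le\delta(\bar\cJ)-(\bar d-d).
\end{equation}

Over $\Bbbk$, the vector $v_{n+1}$ spans the radical of the bilinear form of $q$, and the projection $\pi:V\to W$ preserves bilinear forms. This is the map that induces the special isogeny $\SO_N\to\Sp_{2n}$. Since $q(u+cv_{n+1})=q(u)+c^2$, each vector of $W$ has exactly one preimage on which $q$ vanishes. It follows that $\pi$ is injective on each isotropic subspace, and that it induces a bijection between the isotropic flags of $V$ and those of $W$. The resulting morphism $\cB_{\mathbb F_2}\to\cB'_{\mathbb F_2}$ is surjective, so it takes generic configurations to generic configurations.

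Moreover, $\pi(U\cap F_j)=\pi(U)\cap\pi(F_j)$ for isotropic $U$. For $j\le n$ this follows from the uniqueness just noted, and for $j>n$ from the fact that $F_j$ contains $v_{n+1}$. Thus $\pi(\bar\cJ)$ is an isotropic subbundle of $\cW_e$ with the same rank, degree and positions as $\bar\cJ$. Lemma~\ref{symp} gives $\delta(\bar\cJ)\le\max(0,\bar d)$, and \eqref{special} then gives $\delta(\cJ)\le\max(d-\bar d,d)\le\max(0,d)$.
\end{proof}

\section{The dimension estimate}

From now on we work over $\C$. Given an orthogonal configuration, let $Z$ be the variety of all subbundles $\cS\subset\cV_e$, isotropic or not, with a given rank, a given degree, and given positions $A_1,\dots,A_s$. Its expected dimension is
\[
\ed Z=\chi\bigl(\cS^*\otimes(\cV_e/\cS)\bigr)-\sum_i\bigl|\{(j,k):j\in A_i,\ k\notin A_i,\ j<k\}\bigr| .
\]
Call $\cS$ \emph{exceptional} if $\cP\subset\cS\subset\cP^\perp$, and let $Z^{\rm ex}\subset Z$ be the closed set of exceptional subbundles. It is empty when $e=0$.

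\begin{theorem}\label{proper}
For a generic orthogonal configuration,
\[
\dim(Z\setminus Z^{\rm ex})\le\ed Z\qquad\text{and}\qquad\dim Z^{\rm ex}\le\ed Z+1,
\]
where the empty set has dimension $-\infty$.
\end{theorem}

\begin{proof}
For $\cS\in Z$, let $\cJ$ be the isotropic subbundle that agrees generically with $\cS\cap\cS^\perp$. By Theorem~\ref{orth}, we have $\delta(\cJ)\le1$, and $\delta(\cJ)\le0$ unless $\cS$ is exceptional.

The varieties $Z$ are the fibers of a scheme of finite type over $\cB_\Q$. Partition this scheme into finitely many smooth locally closed $\Q$-subvarieties $Y$, on each of which the rank of $\cJ$ is constant and either all or none of the subbundles are exceptional. By generic smoothness, each map $Y\to\cB_\Q$ is smooth along the fiber over our configuration. It suffices to show that the tangent space of such a fiber at a point $\cS$ has dimension at most $\ed Z+\delta(\cJ)$.

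Identify $\cH=\cS^*\otimes(\cV_e/\cS)$ with the bundle of bilinear forms on $\cS\times\cS^\perp$. Restricting a form to $\cJ\times\cJ$ and symmetrizing, we obtain an exact sequence of bundles
\[
0\to\cN\to\cH\to(\Sym^2\cJ)^*\to0 .
\]
The adjoint bundle $\mathfrak g$ of $\cV_e$ consists of the alternating forms on $\cV_e$, and it maps to $\cN$ by restriction. This map is surjective at every point $z$ with $\cJ_z=\cS_z\cap\cS_z^\perp$, because a form on $\cS_z\times\cS_z^\perp$ that is alternating on the intersection extends to an alternating form. Fix such a point $z$. For all nearby points of $Y$, the radical of the fiber at $z$ has the same dimension, so by Witt's theorem these fibers stay in one orbit of the orthogonal group. Therefore every section of $\cH$ arising from a tangent vector to $Y$ is a section of $\cN$.

Let $T_i\subset\cH_{z_i}$ be the tangent space to the Schubert cell. It consists of the restrictions of the bilinear forms on $V$ that vanish on $F^i_j\times F^i_k$ for $j+k\le N$. Let $\cH'\subset\cH$ be the sheaf of sections with value in $T_i$ at each $z_i$, and put $\cN'=\cN\cap\cH'$. Then $\chi(\cH')=\ed Z$. In a basis adapted to $F^i_\bullet$ and $\cJ_{z_i}$, the image of $T_i$ in $(\Sym^2\cJ_{z_i})^*$ is the annihilator of the products $u_ju_k$ with $j+k\le N$. The image of $\cH'$ in $(\Sym^2\cJ)^*$ thus has Euler characteristic $-\delta(\cJ)$, and so
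\[
\chi(\cN')=\ed Z+\delta(\cJ).
\]
The tangent space of the fiber lies in $H^0(\cN')$. It remains to show that $H^1(\cN')=0$.

Let $\mathfrak g'\subset\mathfrak g$ be the sheaf of sections that preserve the flags. The map $\mathfrak g'\to\cN'$ is generically surjective, so it is surjective on $H^1$. Also $H^1(\mathfrak g)=0$, since $\mathfrak g$ is a sum of line bundles of degree $\ge-1$. The composition
\[
H^0(\mathfrak g/\mathfrak g')\to H^1(\mathfrak g')\to H^1(\cN')
\]
is therefore surjective, and it factors through $H^0(\cN/\cN')$. An element $\xi$ of $H^0(\mathfrak g/\mathfrak g')$ is a first order motion of the flags. By smoothness it lifts to a tangent vector to $Y$, and this provides a global section of $\cN$ with the same image as $\xi$ in $\cN/\cN'$. So the composition is zero, and $H^1(\cN')=0$.
\end{proof}

\section{The vanishing theorem}

Let $X=X_\ell$ be the orbifold obtained from $\PP$ by giving each $z_i$ a cyclic stabilizer of order $\ell$. We use the following standard facts (see \cite{GL} for the category of sheaves). The line bundles on $X$ are the $\cO(\sum d_iz_i)$ with $d_i\in\frac1\ell\Z$; such a bundle has degree $\sum d_i$, and its direct image on $\PP$ is $\cO(\sum\lfloor d_i\rfloor z_i)$. Every vector bundle is filtered by line bundles, and the resulting numbers $d_i$ modulo $\Z$ are its \emph{weights} at $z_i$. Its class in $K_0(X)$ is determined by its rank, degree and weights. The groups $\Ext^2$ vanish, so $\Ext^1$ is right exact in each variable, and $\chi=\dim\Hom-\dim\Ext^1$ is a bilinear form on $K_0(X)$.

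The stack $\Bun_\beta$ of bundles of class $\beta$ is a flag bundle over a stack of vector bundles on $\PP$. It is smooth and irreducible, of dimension $-\chi(\beta,\beta)$. Stacks of bundles filtered by subbundles are also smooth, and the extensions of a fixed bundle $I$ by a fixed bundle $K$ form a stack of dimension $-\chi(I,K)$.

Suppose that $\cV$ is a bundle of rank $N$ on $\PP$ with a complete flag at each $z_i$, and that $a=(a_{ij})$ is an array of elements of $\frac1\ell\Z$ with
\begin{equation}\label{alcove}
a_{i1}\ge\cdots\ge a_{iN}\ge a_{i1}-1\qquad(1\le i\le s).
\end{equation}
Let $\cV[a]$ be the bundle on $X$ that equals $\cV$ away from the marked points and equals $\bigoplus_j\cO(a_{ij}z_i)u_j$ near $z_i$, where $(u_j)$ is a local frame adapted to the flag. By \eqref{alcove}, the choice of frame is immaterial. Subbundles $\cS\subset\cV$ correspond bijectively to subbundles $S\subset\cV[a]$, and $\deg S=\deg\cS+\sum_i\sum_{j\in A_i}a_{ij}$. Semistability refers to this degree.

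For the rest of this section, $E=\cV_e[a]$ for a generic orthogonal configuration. If $\cS\in Z$, then
\[
\chi(S,E/S)=\chi\bigl(\cS^*\otimes(\cV_e/\cS)\bigr)+\sum_i\ \sum_{j\in A_i,\,k\notin A_i}\lfloor a_{ik}-a_{ij}\rfloor .
\]
Each term of the sum is at least $-1$, and is nonnegative if $j>k$. When $e=1$, let $P,P^\perp\subset E$ correspond to $\cP,\cP^\perp$, and put $L=E/P^\perp$. Then $\chi(P,L)=-1+\sum_i\lfloor a_{i1}-a_{iN}\rfloor$, and an exceptional subbundle has $N\in A_i$ and $1\notin A_i$ for all $i$. Theorem~\ref{proper} therefore implies
\begin{equation}\label{bound}
\dim(Z\setminus Z^{\rm ex})\le\chi(S,E/S),\qquad\dim Z^{\rm ex}\le\chi(S,E/S)-\chi(P,L).
\end{equation}

\begin{proposition}\label{ss}
If $e=0$ and some bundle in the class of $E$ is semistable, then $E$ is semistable.
\end{proposition}

\begin{proof}
Let $S$ be a subbundle of $E$. The stack of pairs $S'\subset E'$ in the classes of $S$ and $E$ has pure dimension $\dim\Bun_{[E]}+\chi(S,E/S)$. By \eqref{bound}, its nonempty fiber over $E$ has dimension at most $\chi(S,E/S)$, so it dominates $\Bun_{[E]}$. Semistability is an open condition. Hence some semistable $E'$ has a subbundle in the class of $S$, and $S$ cannot destabilize $E$.
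\end{proof}

\begin{lemma}\label{scale}
If a general bundle of class $\beta$ has a filtration by subbundles with quotients of classes $\gamma_1,\dots,\gamma_t$, then a general bundle of class $m\beta$ has one with quotients of classes $m\gamma_1,\dots,m\gamma_t$.
\end{lemma}

\begin{proof}
Consider the map that forgets the filtration. At a filtered bundle $M$, the cokernel of its differential is $H^1(X,C_M)$, where $C_M$ is the quotient of the endomorphism bundle of $M$ by the subbundle preserving the filtration. By generic smoothness, $H^1(X,C_M)=0$ for some filtered $M$ of the given type. For $M^{\oplus m}$ with the direct sum filtration, the corresponding quotient is a sum of $m^2$ copies of $C_M$. The forgetful map to $\Bun_{m\beta}$ is thus smooth at this point, and hence dominant.
\end{proof}

Call a bundle $M$ on $X$ \emph{balanced} if, at each $z_i$, all elements of $\frac1\ell\Z/\Z$ occur equally often among its weights. We will use the following identity, in which $\mu\in\Z$ and $d$ runs over a set of representatives for $\frac1\ell\Z/\Z$:
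\begin{equation}\label{hermite}
\sum_d\lfloor\mu/\ell-d\rfloor=\mu+\sum_d\lfloor-d\rfloor .
\end{equation}

\begin{theorem}\label{vanish}
If $E$ is semistable and $N$ divides $\ell\deg E$, then there is a balanced bundle $M$ of rank $\ell$ with $\Hom(M,E)=\Ext^1(M,E)=0$.
\end{theorem}

\begin{proof}
For $M$ balanced of rank $\ell$, \eqref{hermite} gives $\chi(M,E)=\ell\deg E+N\chi(M,\cO)$. The integer $\chi(M,\cO)$ can be prescribed freely by adjusting $\deg M$. So there is a class $\beta$ of such bundles with $\chi(\beta,E)=0$.

We first treat a multiple of $\beta$. Let $C$ be the smooth projective curve $y^\ell=\prod_i(z-z_i)$. The natural map $f:C\to X$ is finite and flat, and \'etale over the $z_i$. The bundle $f^*E$ is semistable, since its maximal destabilizing subbundle is Galois invariant and so comes from $E$. By a theorem of Faltings \cite{F}, every semistable bundle on a smooth projective curve has a tensor product with some nonzero bundle for which $H^0=H^1=0$. Choose such a bundle $U$ for $f^*E$, of rank $m$ say, and set $\tilde M=(f_*U)^*$. Then $\tilde M$ is balanced of rank $m\ell$, and
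\begin{equation}\label{falt}
\Hom(\tilde M,E)=\Ext^1(\tilde M,E)=0 .
\end{equation}
The equation $\chi(\tilde M,E)=0$ determines the degree of $\tilde M$, so its class is $m\beta$. By semicontinuity, \eqref{falt} holds for a general $\tilde M$ of class $m\beta$.

Now suppose, for a contradiction, that every $M$ of class $\beta$ admits a nonzero map $\phi:M\to E$. Given such a map, let $K$ be its kernel, $I$ its image, and $S$ the saturation of $I$. Put
\[
T=S/I,\qquad Q=E/I,\qquad x=\dim\Ext^1(T,E/S)=-\chi(T,E/S).
\]
Sort the pairs $(M,\phi)$ according to the class of $I$, the variety $Z$ containing $\cS$, whether $\cS$ is exceptional, and, if it is, the class of $I\cap P$. There are countably many types, so the stack $\mathcal R$ of pairs of one of these types dominates $\Bun_\beta$. Let $Z'$ be $Z^{\rm ex}$ or $Z\setminus Z^{\rm ex}$, whichever belongs to this type.

A point of $\mathcal R$ is obtained by choosing $\cS\in Z'$, a subsheaf $I\subset S$, a bundle $K$, and an extension of $I$ by $K$. For fixed $S$, the choices of $I$ form a scheme with tangent space $\Hom(I,T)$, of dimension $\chi(I,T)$. On the other hand, the fibers of $\mathcal R\to\Bun_\beta$ have positive dimension, because $\phi$ can be rescaled. Hence
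\[
1-\chi(M,M)\le\dim\mathcal R\le\dim Z'+\chi(I,T)-\chi(K,K)-\chi(I,K),
\]
that is, $1\le\dim Z'+\chi(I,T)+\chi(M,I)$. Since $\chi(M,E)=0$, we have $\chi(M,I)=-\chi(K,Q)-\chi(I,Q)$. Also $\chi(I,Q)=\chi(I,T)+\chi(S,E/S)+x$. Substituting, we find
\begin{equation}\label{count}
\chi(K,Q)+x<\dim Z'-\chi(S,E/S).
\end{equation}

By Lemma~\ref{scale}, there is a bundle $\tilde M$ satisfying \eqref{falt} with a subbundle $\tilde K$ of class $m[K]$. Right exactness gives $\Ext^1(\tilde M,Q)=\Ext^1(\tilde K,Q)=0$, and so
\begin{equation}\label{lower}
m\,\chi(K,Q)=\dim\Hom(\tilde K,Q)\ge\dim\Ext^1(\tilde M/\tilde K,Q).
\end{equation}
In particular $\chi(K,Q)\ge0$. If $\cS$ is not exceptional, this contradicts \eqref{bound} and \eqref{count}.

If $\cS$ is exceptional, put $P'=I\cap P$ and apply Lemma~\ref{scale} to the filtration $K\subset\phi^{-1}(P)\subset M$. We may then assume that $\tilde M/\tilde K$ has a subbundle $\tilde P$ of class $m[P']$. As $L$ is a quotient of $Q$, the right side of \eqref{lower} is at least $\dim\Ext^1(\tilde P,L)\ge-m\chi(P',L)$. Furthermore, $P/P'$ is a subsheaf of $T$ and $L$ is a quotient of $E/S$, so
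\[
\chi(P',L)=\chi(P,L)+\dim\Ext^1(P/P',L)\le\chi(P,L)+x .
\]
Therefore $\chi(K,Q)+x\ge-\chi(P,L)$, which again contradicts \eqref{bound} and \eqref{count}.
\end{proof}

\section{Consequences}

Fix points $z_1,\dots,z_s$ that are algebraically independent over $\Q$. The flags that complete them to a generic configuration are then Zariski dense. Let $\Par_G$ be the stack of $G$-bundles on $\PP$ with a Borel reduction at each $z_i$. We need two known results.

\smallskip
(I) (See \cite{LS}.) Let $\cL$ be the positive generator of the Picard group of the stack of $G$-bundles, and let $\cL_i(\lambda)$ be the line bundle on $\Par_G$ associated with the character $-\lambda$ at $z_i$. For weights of level $\ell$,
\[
[\lambda_1,\dots,\lambda_s]^G_\ell=\dim H^0\bigl(\Par_G,\ \cL^\ell\otimes\cL_1(\lambda_1)\otimes\cdots\otimes\cL_s(\lambda_s)\bigr).
\]
For $G=\Spin_N$, the determinant of cohomology $D(\cV)=\det H^0(\cV)^*\otimes\det H^1(\cV)$ of the associated orthogonal bundle $\cV$ is $\cL^2$.

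\smallskip
(II) (See \cite{TW} and \cite{BK2}.) Identify weights with coweights by the invariant form with $(\theta,\theta)=2$. The following are equivalent: (a) $[m\lambda_1,\dots,m\lambda_s]^G_{m\ell}>0$ for some $m\ge1$; (b) some point of $\Par_G$ is semistable for the parabolic weights $\lambda_i/\ell$; (c) the compact form of $G$ contains conjugates of the elements $\exp(2\pi\sqrt{-1}\,\lambda_i/\ell)$ with product $1$. Moreover, the $s$-tuples of points of the fundamental alcove with the property in (c) form a rational polytope.

\smallskip
A weight of $\SL_N$ of level $\ell$ is represented by integers $\mu^1\ge\cdots\ge\mu^N\ge\mu^1-\ell$. A weight of $\Spin_N$ of level $\ell$ is a sequence $\lambda^1\ge\cdots\ge\lambda^n\ge0$ with $\lambda^1+\lambda^2\le\ell$, whose entries lie all in $\Z$ or all in $\frac12+\Z$. In the second case we call $\lambda$ a \emph{spin weight}. The root lattice is $\Z^n$. We write
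\[
\bar\mu=(\mu^1-\mu^N,\dots,\mu^n-\mu^{n+2}),\qquad\hat\lambda=(\lambda^1,\dots,\lambda^n,0,-\lambda^n,\dots,-\lambda^1).
\]

For an orthogonal bundle $\cV$, we may define $\cV[a]$ using only those adapted frames in which the form is $q$. Say that $a$ is \emph{admissible} if the result does not depend on the choice of such frames. This holds under \eqref{alcove}, but we will need other cases as well.

\begin{lemma}\label{theta}
Let $\mu_1,\dots,\mu_s\in\Z^N$ be such that $a=(\mu_i^j/\ell)$ is admissible and each $\bar\mu_i$ is dominant of level $2\ell$. Suppose that for some point of $\Par_{\Spin_N}$ and some balanced bundle $M$ of rank $\ell$, we have $\Hom(M,\cV[a])=\Ext^1(M,\cV[a])=0$. Then $[\bar\mu_1,\dots,\bar\mu_s]^{\Spin_N}_{2\ell}>0$.
\end{lemma}

\begin{proof}
Keep $M$ fixed and let the point vary. The bundles $M^*\otimes\cV[a]$ have Euler characteristic $0$, so the line bundle $D(M^*\otimes\cV[a])$ has a canonical section, which is nonzero wherever the cohomology vanishes. We identify this line bundle.

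Let $\epsilon_j$ be the weight of $v_j$, so that $\epsilon_{N+1-j}=-\epsilon_j$. Filter $M$ by line bundles, and consider a quotient $\cO(\sum d_iz_i)$. The direct image of $\cV[a](-\sum d_iz_i)$ on $\PP$ has the local frame $t^{-\lfloor a_{ij}-d_i\rfloor}u_j$, where $t=z-z_i$. Comparing it and $\cV$ with a common subsheaf $\cV(-c\sum z_i)$, we see that its determinant of cohomology is
\[
D(\cV)\otimes\bigotimes_i\cL_i\Bigl(\sum_j\lfloor a_{ij}-d_i\rfloor\epsilon_j\Bigr).
\]
Take the product over the $\ell$ quotients. By \eqref{hermite} and the relation $\sum_j\epsilon_j=0$, the result is $\cL^{2\ell}\otimes\bigotimes_i\cL_i(\bar\mu_i)$. Now apply (I).
\end{proof}

\subsection*{A. From $\SL$ to $\Spin$}
Taking $e=0$, we obtain \eqref{res}.

\begin{theorem}\label{restrict}
If $\mu_1,\dots,\mu_s$ are weights of $\SL_N$ of level $\ell$ with $[\mu_1,\dots,\mu_s]^{\SL_N}_\ell>0$, then $[\bar\mu_1,\dots,\bar\mu_s]^{\Spin_N}_{2\ell}>0$.
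\end{theorem}

\begin{proof}
Let $a=(\mu_i^j/\ell)$ and $E=\cV_0[a]$, with generic isotropic flags. By (II), some bundle in the class of $E$ is semistable, so $E$ is semistable by Proposition~\ref{ss}. The hypothesis also forces $\sum\mu_i$ into the root lattice, so $N$ divides $\sum_{i,j}\mu_i^j=\ell\deg E$. The claim follows from Theorem~\ref{vanish} and Lemma~\ref{theta}.
\end{proof}

\subsection*{B. From $\SU$ to $\SO$}
A conjugacy class of $\SO(N)$ is given by real numbers $\frac12\ge b^1\ge\cdots\ge b^n\ge0$, its eigenvalues being $1$ and $\exp(\pm2\pi\sqrt{-1}\,b^j)$. The vector $\hat b$ lies in the fundamental alcove of $\SU(N)$.

\begin{theorem}\label{eigen}
Let $C_1,\dots,C_s$ be conjugacy classes of $\SO(2n+1)$, and let $\hat C_i$ be the conjugacy class of $\SU(2n+1)$ containing $C_i$. Then $1\in C_1\cdots C_s$ if and only if $1\in\hat C_1\cdots\hat C_s$.
\end{theorem}

\begin{proof}
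Only the ``if'' part needs proof. The tuples $(b_1,\dots,b_s)$ with $1\in\hat C_1\cdots\hat C_s$ form a rational polytope, and those with $1\in C_1\cdots C_s$ form a closed set. So we may assume that the $b_i$ are rational. By (II), $[\ell\hat b_1,\dots,\ell\hat b_s]^{\SL_N}_\ell>0$ for some $\ell$, whence $[2\ell b_1,\dots,2\ell b_s]^{\Spin_N}_{2\ell}>0$. Apply (II) to $\Spin_N$ and project to $\SO(N)$.
\end{proof}

\subsection*{C. Saturation}
To reach all weights of $\Spin_N$, we need the case $e=1$ for weights with $\lambda^1>\ell/2$, and a rounding argument for spin weights.

\begin{theorem}\label{main}
Let $\lambda_1,\dots,\lambda_s$ be weights of $\Spin_{2n+1}$ of level $\ell$ whose sum is in the root lattice. If $[m\lambda_1,\dots,m\lambda_s]^{\Spin_{2n+1}}_{m\ell}>0$ for some $m\ge1$, then
\[
[2\lambda_1,\dots,2\lambda_s]^{\Spin_{2n+1}}_{2\ell}>0 .
\]
\end{theorem}

\begin{proof}
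We first normalize the weights. Let $\cV$ be an $\SO_N$-bundle with isotropic flags. At each $z_i$ with $\lambda_i^1>\ell/2$, replace the frame vectors $u_1,u_{n+1},u_N$ by $tu_N,-u_{n+1},t^{-1}u_1$, and replace $\lambda_i^1$ by $\ell-\lambda_i^1$. The change of frame normalizes the Iwahori subgroup, as it interchanges the affine simple roots $\alpha_0$ and $\alpha_1$ and fixes the others. It therefore defines an automorphism $\cV\mapsto\cV'$ of $\Par_{\SO_N}$. The new weights $\nu_i$ are dominant, with $\nu_i^1\le\ell/2$, and
\[
\cV[\hat\lambda/\ell]=\cV'[\hat\nu/\ell]
\]
as bundles on $X_{2\ell}$.

The stack $\Par_{\SO_N}$ is smooth and has two components, one of which consists of the bundles that lift to $\Spin_N$. As $\cV$ runs over that component, $\cV'$ runs over a component as well. For one value of $e$, the latter contains the bundle $\cV_e$ with arbitrary isotropic flags, and these points form a dense open substack because $H^1(\mathfrak g)=0$.

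By (II), there is a point of $\Par_{\Spin_N}$ for which $\cV[\hat\lambda/\ell]$ has no isotropic subbundle of positive degree. This vector bundle is then semistable: a maximal destabilizing subbundle $S$ would satisfy $\Hom(S,S^*)=0$, and so would be isotropic. By openness, we may assume that $\cV'=\cV_e$ and that its configuration is generic. Thus $E=\cV_e[\hat\nu/\ell]$ is semistable of degree $0$.

Next, let $\Sigma$ be the set of $i$ for which $\lambda_i$ is a spin weight. The root lattice condition says that $|\Sigma|=2h$ is even. For $\Gamma\subset\Sigma$, define $E_\Gamma$ in the same way as $E$, but with the middle entry of $\hat\nu_i$ changed to $\frac12$ for $i\in\Gamma$ and to $-\frac12$ for $i\in\Sigma\setminus\Gamma$. Condition \eqref{alcove} still holds, and $\ell\deg E_\Gamma=|\Gamma|-h$. Let
\[
g(\Gamma)=\max\{\ell\deg I:\ I\text{ a subsheaf of }E_\Gamma\}\ge0 .
\]
The maximum is attained at a subbundle, and it is an integer because $|\Sigma|$ is even. We have $E_\emptyset\subset E\subset E_\Sigma$, and $E_\Sigma/E$ is a torsion sheaf of degree $h/\ell$. So $g(\emptyset)=0$ and $g(\Sigma)\le h$. If $I\subset E_\Gamma$ and $I'\subset E_{\Gamma'}$, then $I\cap I'\subset E_{\Gamma\cap\Gamma'}$ and $I+I'\subset E_{\Gamma\cup\Gamma'}$. Hence
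\begin{equation}\label{super}
g(\Gamma)+g(\Gamma')\le g(\Gamma\cap\Gamma')+g(\Gamma\cup\Gamma').
\end{equation}
Choose $\Gamma$ maximal subject to $g(\Gamma)=0$. Then $g(\Gamma\cup\{i\})\ge1$ for every $i\in\Sigma\setminus\Gamma$, and repeated use of \eqref{super} gives $g(\Sigma)\ge2h-|\Gamma|$. Thus $|\Gamma|\ge h$, so that $\deg E_\Gamma\ge0$. Since $g(\Gamma)=0$, the bundle $E_\Gamma$ is semistable of degree $0$.

Finally, twist $E_\Gamma$ by $\cO(\sum_{i\in\Sigma}z_i/2\ell)$. The result is a semistable bundle $\cV_e[a]$ with all $a_{ij}\in\frac1\ell\Z$ and $\ell\deg\cV_e[a]=Nh$, so Theorem~\ref{vanish} applies to it. In terms of the original bundle $\cV$ it equals $\cV[\mu/\ell]$, where $\mu_i=\hat\lambda_i$ for $i\notin\Sigma$, and $\mu_i$ agrees with $\hat\lambda_i+(\frac12,\dots,\frac12)$ outside the middle entry for $i\in\Sigma$. The array $\mu/\ell$ is admissible, because $\cV[\mu/\ell]=\cV'[a]$ for every $\cV$. Since $\bar\mu_i=2\lambda_i$, Lemma~\ref{theta} completes the proof.
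\end{proof}

\begin{remark}\label{last}
(a) The factor $2$ cannot be lowered. The weight $\omega_1=(1,0,\dots,0)$ is in the root lattice, and $[\omega_1,\omega_1,\omega_1]^{\Spin_N}_\ell=0$ for all $\ell$ because $(\C^N)^{\otimes3}$ has no invariants. On the other hand, the trace of a product of three traceless symmetric matrices shows that $[2\omega_1,2\omega_1,2\omega_1]^{\Spin_N}_{2\ell}>0$ for large $\ell$. Without the root lattice condition, Theorem~\ref{main} applied to the weights $2\lambda_i$ gives \eqref{sat} with $d=4$.

(b) The matrices $\operatorname{diag}(1,1,-1,-1)$, $\operatorname{diag}(1,-1,1,-1)$ and $\operatorname{diag}(1,-1,-1,1)$ have product $1$, and each is conjugate in $\SU(4)$ to an element of the compact form of $\Sp_4$. Three such involutions with product $1$ in the symplectic group would commute. They would then be simultaneously diagonalizable as $2\times2$ quaternionic matrices, each with exactly one entry $-1$, which is impossible. So Theorem~\ref{eigen}, and with it Theorem~\ref{proper}, fails for symplectic groups. Our method does not decide whether the fusion rules of $\Sp_{2n}$ or $\Spin_{2n}$ have a saturation factor independent of $n$.
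\end{remark}

\end{document}
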